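# A graph metric within a constant of the Euclidean metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct an unweighted graph on $\mathbb Z^n$ whose graph distance differs from the Euclidean distance by at most a constant. For $n=2$ this answers a question of Erdős, Pach, Kleiner, Benjamini, Kozma and Schramm. For $n\ge3$ it answers a question of Burago and Ivanov, which was open even with real edge lengths. We also construct a Riemannian manifold of bounded geometry that admits no such approximation, even with real edge lengths.

## 1. Introduction

Is there a graph on $\mathbb Z^2$ in which the number of edges on a shortest path always equals the Euclidean distance between its ends, up to a bounded error? This question was raised independently by Erdős, Pach, Kleiner, Benjamini, Kozma and Schramm; see [3, 6, 10, 11]. The previous results are as follows, with $r$ denoting Euclidean distance.

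- Pach, Pollack and Spencer [10] obtained error $\varepsilon r+O_\varepsilon(1)$ for each $\varepsilon>0$.
- For weighted planar graphs, Radin and Sadun [12] obtained error $o(r)$, and Cai, Chen, Du, Filtser, Pettie and Skora [7] obtained $O(r^{8/9})$.
- The best bound for unweighted graphs is $o(r^{5/6})$, due to Pach and Tardos [11].
- Burago and Ivanov [6] obtained bounded error in the plane using *real* edge lengths.

Burago and Ivanov call a metric graph *uniform* if its degrees are bounded and its edge lengths lie between two positive constants. They ask which manifolds are at finite Gromov–Hausdorff distance from a uniform graph. They leave the case of $\mathbb R^3$ open, and note that they know no manifold of bounded geometry for which the answer is negative. We settle these two questions and the unweighted problem.

**Theorem 1.** *Let $n\ge2$. Let $\|\cdot\|$ be the Euclidean norm on $\mathbb R^n$, or any norm whose unit sphere is $C^2$ with positive Gaussian curvature. There are an unweighted graph $G$ of maximum degree $3$ with vertex set $\mathbb Z^n$ and a constant $C$ such that*
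$$\bigl|\,d_G(p,q)-\|p-q\|\,\bigr|\le C\qquad\text{for all }p,q\in\mathbb Z^n .$$

**Theorem 2.** *There is a complete connected Riemannian $9$-manifold, with bounded sectional curvature and positive injectivity radius, whose Gromov–Hausdorff distance from every uniform graph is infinite.*

Theorem 1 makes no claim of planarity. For planar unweighted graphs satisfying a natural ordering hypothesis, Benjamini [4] has shown that a logarithmic error is unavoidable.

**Idea of the proof of Theorem 1.** As in [7, 11], we lay out straight roads at all scales. For the errors of the different scales to be summable, the density of roads must grow with the scale. So the roads have to share edges, without creating shortcuts.

Take two roads that cross at a small angle, and make them share a fraction $c$ of their length. The saving in length is of order $c$, while the worst shortcut grows only by a factor $1+O(c^2)$. Shortcuts at different junctions do not add up, because a path that changes roads pays for the turn. By iterating, we reduce the density by a large factor while the error grows by a small power of that factor. This makes room for the roads of the next scale.

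To obtain integer lengths, we record length modulo $1$ as an extra coordinate and join roads only where this coordinate agrees too.

## 2. Networks

Until Section 6, $C$ denotes constants depending only on the norm. Put $d=n-1$, and let $|\cdot|$ be the maximum norm.

A vector $Z=(x,t,a)\in\mathbb R^d\times\mathbb R\times\mathbb R$ has *displacement* $(x,t)\in\mathbb R^n$, *duration* $t$ and *cost* $a$. If $t>0$, its *velocity* is $v(Z)=x/t$. Its *excess* is
$$\Phi(Z)=a-\|(x,t)\| .$$
The function $\Phi$ is concave and superadditive.

The function $f(v)=\|(v,1)\|$ has positive definite Hessian. Put $D(w,v)=f(w)-f(v)-\nabla f(v)\cdot(w-v)$. All velocities below have norm at most $10$, and in this range there is $\kappa\ge1$ with
$$\kappa^{-1}|w-v|^2\le D(w,v)\le\kappa|w-v|^2. \tag{1}$$
Define linear functions of $Z$ by
$$y_v(Z)=x-tv,\qquad b_v(Z)=a-tf(v)-\nabla f(v)\cdot y_v(Z).$$
For $t>0$,
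$$v(Z)=v+y_v(Z)/t,\qquad b_v(Z)=\Phi(Z)+t\,D(v(Z),v). \tag{2}$$

A *scale* is a pair $(L,\varepsilon)$ with $0<\varepsilon\le L$. Its *angle* is $\delta=\sqrt{\varepsilon/L}$, and its *boxes* are
$$B_v=\{Z:\ |t|\le L,\ |y_v(Z)|\le\delta L,\ |b_v(Z)|\le\varepsilon\}.$$
We count points of a rectangular lattice in a translate of $\lambda B_v$ by choosing first $t$, then the coordinates of $x$, then $a$. Whatever $v$ is, these range over intervals of lengths $2\lambda L$, $2\lambda\delta L$ and $2\lambda\varepsilon$.

**Lemma 3.** *(a) If $|v-w|\le2\delta$, then $B_v\subset CB_w$.*

*(b) Let $Z$ have duration $L$, and let $\omega\in\lambda B_{v(Z)}$ with $\lambda\le1/2$. Then $Z+\omega$ has duration in $[L/2,3L/2]$, velocity within $2\lambda\delta$ of $v(Z)$, and excess within $C\lambda\varepsilon$ of $\Phi(Z)$.*

*Proof.* Part (a) follows from (1) and the identities
$$y_w=y_v+t(v-w),\qquad b_w=b_v+tD(v,w)+(\nabla f(v)-\nabla f(w))\cdot y_v .$$
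For (b), apply (1) and (2) to $Z+\omega$ with $v=v(Z)$. ∎

Let $\mathbb M=\mathbb R^d\times\mathbb R\times(\mathbb R/\mathbb Z)$. Its last two coordinates are called *time* and *phase*. A *network* is a countable directed multigraph with the following data.

- Each vertex $u$ has a *position* $z_u\in\mathbb M$ and a *label* $v_u\in\mathbb R^d$. Different vertices may have the same position.
- Each edge $e$ from $u$ to $u'$ has a vector $Z_e\in\mathbb R^{n+1}$ of positive duration, with $z_{u'}=z_u+Z_e$ in $\mathbb M$.

Paths in a network are directed. The vector of a path is the sum of the vectors of its edges. Duration, velocity and excess of edges and paths refer to their vectors.

A network is *tame* at scale $(L,\varepsilon)$ if:

- **(T1)** every path has excess at least $-\varepsilon$, and every edge has excess at most $2\varepsilon$;
- **(T2)** all labels and edge velocities have norm at most $2+\delta$, and the velocity of each edge is within $\delta$ of the labels of both its ends.

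It is an *$(L,\varepsilon)$-network* if, in addition, all edges have duration $L$ and all vertices have times in $L\mathbb Z$. Its *load* is then the supremum, over $z$ and $v$, of the number of edges that start in $z+B_v$ and have velocity within $\delta$ of $v$.

We use the following consequence of superadditivity several times:

> $(*)$ If a path is cut into $m$ pieces of excess at least $\varepsilon$ and at most $m+1$ pieces of excess at least $-\varepsilon$, then its excess is at least $-\varepsilon$.

We need three operations.

*Subdividing* an edge with vector $Z$ replaces it by a path with vectors $\lambda_iZ$, where $\lambda_i>0$ and $\sum\lambda_i=1$. The new vertices are labelled $v(Z)$. This preserves tameness, because the vector of each new path is a convex combination of vectors of old paths and $0$.

*Adding a dummy* means adding an isolated edge, with both ends labelled by its velocity.

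*Moving* the vertices by vectors $\omega_u$ replaces $z_u$ by $z_u+\omega_u$, and $Z_e$ by $Z_e+\omega_{u'}-\omega_u$. Labels are unchanged.

Finally, a network $\mathcal N'$ *carries* $\mathcal N$ if:

- every vertex of $\mathcal N$ is a vertex of $\mathcal N'$, with the same position, label and degree;
- all other vertices of $\mathcal N'$ have degree at most $3$;
- for every edge of $\mathcal N$, there is a path in $\mathcal N'$ with the same ends and the same vector.

This relation is transitive.

## 3. Merging edges

Fix a lattice $\Gamma=P\mathbb Z^d\times\tau\mathbb Z\times h\mathbb Z$ with $1/h\in\mathbb N$, and let $\bar\Gamma$ be its image in $\mathbb M$. A *bundle* is a set of edges with a common vector, whose initial positions run exactly once through a coset of $\bar\Gamma$ with times in $\tau\mathbb Z$. The duration and velocity of a bundle are those of its vector.

A finite family of disjoint bundles has *density at most $\mu$ at resolution $\rho$* if, for every axis-parallel cube in $\mathbb R^d$ of any side $r$, the durations of the bundles with velocity in that cube sum to at most $\mu(r+\rho)^d$.

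**Lemma 4 (merging).** *There are $c,\gamma\in(0,1/8)$ and an integer $k\ge8$, depending only on the norm, such that*
$$(1-c/4)(1+\gamma)^n<1 \tag{3}$$
*and the following holds. Let $(T,\beta)$ and $(T',\beta')=(T/k^2,(1+\gamma)\beta)$ be scales with angles $\rho$ and $\rho'$. Assume that*
$$T'\in\tau\mathbb Z,\qquad P\le\sqrt{\beta T'},\qquad h\le\beta/k. \tag{4}$$
*Let $\mathcal N$ be tame at scale $(T,\beta)$. Let $\mathcal F$ be a family of bundles of duration $T$ in $\mathcal N$, of density at most $\mu$ at resolution $\rho$.*

*Then $\mathcal N$ is carried by a network that is tame at scale $(T',\beta')$ and whose edges are those of $\mathcal N$ outside $\mathcal F$, together with a family of bundles of duration $T'$ and density at most $(1-c/4)\mu$ at resolution $\rho'$.*

*Proof.* We take $c$ to be the reciprocal of a large integer, and then $k$ to be a sufficiently large multiple of $2/c$. The constants $C$ in this proof do not depend on $c$ or $k$. Put
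$$S=T/k,\qquad \sigma=\sqrt{8\kappa\beta/S}.$$
The three ratios $\rho/\sigma$, $\sigma/\rho'$ and $P/(S\sigma)$ are at most $Ck^{-1/2}$.

**Pairing the bundles.** Subdivide each edge of $\mathcal F$ into $k$ equal parts. This gives bundles of duration $S$ whose vectors satisfy $|\Phi|\le2\beta/k$.

Tile $\mathbb R^d$ by half-open cubes of side $\sigma$, and pair the cubes so that paired cubes differ by a translation of $2\sigma$ along the first axis. Each cube contains the velocities of at most
$$N=\lfloor\mu(\sigma+\rho)^d/S\rfloor$$
bundles. In each pair of cubes that contains such a velocity, add bundles of dummies of duration $S$ and excess $0$ until each of the two cubes has exactly $N$ bundles. Every path still has excess at least $-\beta$. Call this the *old* network, and match the bundles of each cube with those of its partner.

**The junction.** Consider two matched bundles, with vectors $Z_1,Z_2$ and velocities $v_1,v_2$. We have $\sigma\le|v_1-v_2|\le3\sigma$. By continuity, some $w$ on the segment $[v_1,v_2]$ satisfies $D(w,v_1)=D(w,v_2)$. Let $Y$ be the vector with duration $cS$, velocity $w$ and excess $-cS\,D(w,v_1)$. By (1) and (2), for small $c$,
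$$b_{v_1}(Y)=b_{v_2}(Y)=0,\qquad -\beta\le\Phi(Y)\le0. \tag{5}$$

The midpoints of the edges of the two bundles form two cosets of $\bar\Gamma$, whose times differ by multiples of $\tau$. Hence the first coset is the translate of the second by a vector $\omega$ of duration $0$ with
$$|x(\omega)|\le P,\qquad |b_{v_2}(\omega)|\le h .$$
Put $\omega_1=0$ and $\omega_2=\omega$.

For each $z$ in the first coset, let $e_i$ be the edge of the $i$th bundle with midpoint $z-\omega_i$. Delete $e_1$ and $e_2$. Add two new vertices at $z-Y/2$ and $z+Y/2$, labelled $w$, and join them by a *trunk* with vector $Y$. For $i=1,2$, add a *leg* from the start of $e_i$ to the start of the trunk, and a leg from the end of the trunk to the end of $e_i$. Their vectors are, respectively,
$$I_i=\tfrac12(Z_i-Y)+\omega_i,\qquad O_i=\tfrac12(Z_i-Y)-\omega_i .$$
Do this for all matched pairs. Since $I_i+Y+O_i=Z_i$, the new network carries the old one.

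**Partial passages through a junction.** Let $X$ be one of $I_i$, $O_i$, $I_i+Y$, $Y+O_i$. Then $X=\frac12(Z_i\pm Y)\pm\omega_i$ has duration in $[S/4,S]$. By (4) and (5), for large $k$,
$$|y_{v_i}(X)|\le\tfrac32cS\sigma+P\le2cS\sigma,\qquad |b_{v_i}(X)|\le\beta/k+h\le c^2\beta .$$
So (1) and (2) give
$$|v(X)-v_i|\le8c\sigma,\qquad |\Phi(X)|\le(1+512\kappa^2)c^2\beta . \tag{6}$$
Put $\gamma=2(1+512\kappa^2)c^2$. Since $\gamma$ is quadratic in $c$, inequality (3) holds for small $c$.

**Changing roads.** A *switch* is a passage $I_i+Y+O_j$ with $i\ne j$. Its vector is $\frac12(Z_1+Z_2)\pm\omega$. With $\bar v=(v_1+v_2)/2$,
$$\Phi\Bigl(\frac{Z_1+Z_2}2\Bigr)=\frac{\Phi(Z_1)+\Phi(Z_2)}2+S\,\frac{D(v_1,\bar v)+D(v_2,\bar v)}2\ge-\frac{2\beta}k+\frac{S\sigma^2}{4\kappa}=2\beta-\frac{2\beta}k .$$
By (2) with $v=v_2$, adding $\pm\omega$ changes the excess by at most $h+C\sigma P\le C\beta k^{-1/2}$. Thus, for large $k$, every switch has excess at least $\beta$.

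**Tameness.** Take a path between two old vertices and remove its switches. Each remaining piece has the vector of an old path, so by $(*)$ the whole path has excess at least $-\beta$.

Any other nontrivial path is either a single trunk, or a path of this kind (possibly trivial) with at most two partial passages attached. By (5) and (6), its excess is at least $-(1+\gamma)\beta$. Legs and trunks have excess at most $\beta$. So (T1) holds at scale $(T',\beta')$.

Legs and trunks have velocities within $4\sigma$ of both $v_1$ and $v_2$. Every dummy has velocity within $3\sigma$ of a velocity of $\mathcal F$. Since $\rho+C\sigma\le\rho'$ for large $k$, (T2) holds too.

**Density.** A matched pair of bundles, of total duration $2S$, has become five bundles of total duration
$$4\cdot\tfrac12(1-c)S+cS=(2-c)S .$$
Charge $(1-c/2)S$ to each of the two parent bundles. If one of the five has velocity in a cube of side $r$, then both parents belong to $\sigma$-cubes contained in the concentric cube of side $r+10\sigma$. So the new bundles with velocity in the given cube have total duration at most
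$$\Bigl(1-\frac c2\Bigr)SN\,\frac{(r+10\sigma)^d}{\sigma^d}\le\Bigl(1-\frac c2\Bigr)\Bigl(1+\frac\rho\sigma\Bigr)^d\mu\,(r+10\sigma)^d\le\Bigl(1-\frac c4\Bigr)\mu\,(r+\rho')^d$$
for large $k$.

Finally, subdivide the legs and trunks into edges of duration $T'=S/k$. This is possible because $ck$ and $(1-c)k/2$ are integers, and it does not change the density. ∎

## 4. Compression

**Proposition 5.** *There are integers $K\ge64$ and $R\ge2$, and a function $\Lambda_0$, all depending only on the norm, with the following property. Let $1/\varepsilon\in\mathbb N$, $L\ge KR\varepsilon$ and $\Lambda\ge\Lambda_0(\Delta)$. Let $\mathcal N$ be an $(L,\varepsilon)$-network with degrees at most $\Delta$ and load at most $\Lambda$.*

*Then its vertices can be moved by vectors $\omega_u\in B_{v_u}$ so that the moved network is carried by an $(L/K,R\varepsilon)$-network of load at most $\Lambda/2$.*

It is important that $K$ and $R$ do not depend on $\Delta$.

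We use two standard tools.

- *McDiarmid's inequality* [9]. Let $X$ be a function of $m$ independent variables that changes by at most $\Delta$ when one variable is changed. Then $\Pr(X\ge\mathbb EX+\lambda)\le\exp(-2\lambda^2/(m\Delta^2))$.
- *The Lovász local lemma* [2]. Consider events, each determined by finitely many members of a family of independent finite-valued variables. Suppose each has probability at most $p$ and shares variables with at most $m$ others. If $ep(m+1)\le1$, some assignment avoids all the events. For countably many events this follows from the finite case by compactness.

*Proof.* Let $s$ be a large integer, fixed at the end. The constants $C$ in this proof do not depend on $s$. Put
$$K=2^sk^{2s},\qquad R=\lceil5(1+\gamma)^s\rceil,\qquad P=\delta L/K,\qquad\tau=L/K,\qquad h=\varepsilon/K,$$
and let $\Gamma$ be the corresponding lattice.

**Step 1: arranging the edges in bundles.** For a small constant $\alpha\le1/4$, let
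$$\Omega_u=\{\omega\in\alpha B_{v_u}:\ z_u+\omega\in\bar\Gamma\}.$$
Once $\alpha K\ge1$, we have $(\alpha K)^{n+1}\le\#\Omega_u\le K^{n+1}$. Distinct elements of $\Omega_u$ give distinct positions, since $2\alpha\varepsilon<1$. We will move each $u$ by some $\omega_u\in\Omega_u$.

By Lemma 3, we can fix $\alpha$ so that for every edge $e$ from $u$ to $u'$, each of
$$Z_e-\omega_u,\qquad Z_e+\omega_{u'},\qquad Z_e+\omega_{u'}-\omega_u$$
has duration in $[L/2,3L/2]$, velocity within $\delta$ of $v(Z_e)$, and excess within $\varepsilon$ of $\Phi(Z_e)$. We also require $C\alpha\le1$ for the constant of Lemma 3(a).

Moved edges then have excess in $[-2\varepsilon,3\varepsilon]$. A moved path $e_1\cdots e_m$ from $u$ to $u'$, with $m\ge2$, has vector
$$(Z_{e_1}-\omega_u)+(Z_{e_2}+\dots+Z_{e_{m-1}})+(Z_{e_m}+\omega_{u'}).$$
Hence every moved path has excess at least $-5\varepsilon$.

Choose the $\omega_u\in\Omega_u$ uniformly and independently. An edge *lands in the slot* $(z,Z)\in\bar\Gamma\times\Gamma$ if, after the move, it starts at $z$ and has vector $Z$.

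If an edge $e$ starting at $u$ can land in $(z,Z)$, then $|v(Z_e)-v(Z)|\le\delta$, and Lemma 3(a) gives $z_u\in z+B_{v(Z)}$. So at most $\Lambda$ edges can land in a given slot. Landing there determines the moves of both ends of the edge, so it has probability at most
$$\theta=(\alpha K)^{-2n-2}.$$

The number of edges in a slot therefore has mean at most $\theta\Lambda$. It depends on at most $2\Lambda$ variables, each of which affects it by at most $\Delta$. It exceeds $2\theta\Lambda$ with probability at most $\exp(-\theta^2\Lambda/\Delta^2)$.

Each variable affects at most $\Delta K^{2n+2}$ slots. So each of these bad events shares variables with at most $2\Lambda\Delta K^{2n+2}$ others. If $\Lambda$ is large in terms of $\Delta$ and $K$, the local lemma gives a move after which every slot holds at most $2\theta\Lambda$ edges. Fix this move.

Let $\mathcal Z\subset\Gamma$ be the finite set of vectors of moved edges. Add dummies until every slot $(z,Z)$ with $Z\in\mathcal Z$ holds exactly $\lfloor2\theta\Lambda\rfloor$ edges. The edges now split into bundles, $\lfloor2\theta\Lambda\rfloor$ for each $Z\in\mathcal Z$.

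Counting $t$, then $x$, then $a$, the number of $Z\in\mathcal Z$ with velocity in a cube of side $r$ is at most
$$(K+1)\Bigl(1+\frac{3Kr}{2\delta}\Bigr)^d(5K+1)\le CK^{n+1}\delta^{-d}(r+\delta)^d .$$
So at resolution $\delta$ the bundles have density at most
$$\mu=C\Lambda LK^{-n-1}\delta^{-d}=C\Lambda\,\varepsilon^{-n}P^d\tau h. \tag{7}$$
The last equality uses $\delta^2L=\varepsilon$.

**Step 2: repeated merging.** Put $T_0=L/2^s=k^{2s}\tau$. The network is tame at scale $(T_0,5\varepsilon)$, whose angle exceeds $2\delta$. Subdivide each edge into as many pieces of duration $T_0$ as possible, followed by pieces of duration $\tau$. The short pieces account for at most a fraction $2^{1-s}$ of the duration of each edge, so their bundles have density at most $2^{1-s}\mu$.

Apply Lemma 4 to the long pieces, then to the resulting family, and so on, $s$ times in all. At each application $T'$ is a multiple of $\tau$, and $\varepsilon\le\beta\le\beta'\le R\varepsilon\le\tau$. Moreover $P\le\sqrt{\varepsilon\tau}$ and $h\le\varepsilon/k$. So the hypotheses of the lemma hold.

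We obtain a $(\tau,R\varepsilon)$-network carrying the moved network. Its edges form bundles of density at most
$$\mu'=3(1-c/4)^s\mu$$
at resolution $\delta'=\sqrt{R\varepsilon/\tau}$.

**Step 3: the new load.** At most $\mu'(3\delta')^d/\tau$ bundles have velocity within $\delta'$ of a given $v$. Each has at most $C(\delta'\tau/P)^dR\varepsilon/h$ edges starting in a given translate of a box of scale $(\tau,R\varepsilon)$. By (7), the load is at most
$$\frac{C\mu'(R\varepsilon)^n}{P^d\tau h}\le C\bigl[(1-c/4)(1+\gamma)^n\bigr]^s\Lambda .$$
By (3), this is at most $\Lambda/2$ for some $s$ depending only on the norm. ∎

## 5. Proof of Theorem 1

From now on $K$ and $R$ are fixed, and $C$ may depend on them.

### 5.1. Roads at all scales

Let $L_0\ge1$ be a large constant, chosen in §5.2. Put
$$L_j=K^jL_0,\qquad\varepsilon_j=R^{-j}.$$
Write $\delta_j$ and $B^j_v$ for the angle and boxes of the scale $(L_j,\varepsilon_j)$. Note that $\delta_{j+1}\le\delta_j/8$.

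The *stations of level $j$* are vertices, one for each pair consisting of

- a position in the image in $\mathbb M$ of $\frac14\delta_jL_j\mathbb Z^d\times L_j\mathbb Z\times\varepsilon_j\mathbb Z$, and
- a label in $\frac12\delta_j\mathbb Z^d$ of norm at most $2$.

Fix $J\ge0$. No constant below depends on $J$. Let $\mathcal N_{J+1}$ be empty. For $j=J,J-1,\dots,0$, construct $\mathcal N_j$ as follows.

1. Apply Proposition 5 to $\mathcal N_{j+1}$, obtaining an $(L_j,\varepsilon_j)$-network.
2. Add the stations of level $j$.
3. Add all possible *links*. A link is an edge, in either direction, between a station of level $j$ and a station of level $j$ or $j+1$ in its current position. It must have duration $L_j$, excess in $[\varepsilon_j,2\varepsilon_j]$, and velocity within $\delta_j$ of the labels of both ends.

By $(*)$, $\mathcal N_j$ is an $(L_j,\varepsilon_j)$-network. We must check that degrees and loads stay bounded, so that step 1 is legitimate.

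Consider the stations of level $j$ or $j+1$ with label within $2\delta_j$ of a given $v$ and current position in a given set $z+CB_v^j$. They have been moved at most once, and $B_w^{j+1}\subset KB_w^j$ for all $w$. By Lemma 3(a), their original positions lie in $z+C'B^j_v$. Counting lattice points shows that their number is bounded by a constant.

A link at $u$ has its vector in $CB^j_{v_u}$, by (2). Two given stations are joined by at most two links, since $\varepsilon_j\le1$. Hence the links added at stage $j$ have degrees and load at most a constant $\Delta_0$ depending only on the norm.

Put $\Delta=2\Delta_0+3$ and $\Lambda=\max(2\Delta_0,\Lambda_0(\Delta))$. Each station receives links at no more than two stages, and all other vertices have degree at most $3$. By induction, every $\mathcal N_j$ has degrees at most $\Delta$ and load at most $\Lambda/2+\Delta_0\le\Lambda$.

Next we find short paths. Fix a line $\ell=\{(x_0+tv,t):t\in\mathbb R\}$ with $|v|\le1$. For each $j$, choose a level-$j$ label $v^j$ within $\delta_j/4$ of $v$. Call a station of level $j$ *good* if its label is $v^j$ and its position in $\mathcal N_j$ satisfies $|x-x_0-tv|\le\delta_jL_j/8$.

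**Lemma 6.** *Let $0\le j\le J$, and let $t^-,t^+\in L_j\mathbb Z$ satisfy $0\le t^+-t^-\le L_J$. Then $\mathcal N_j$ contains a path from a good level-$j$ station at time $t^-$ to one at time $t^+$, whose vector $Z$ satisfies*
$$b_v(Z)\le C\sum_{i=j}^J\varepsilon_i .$$

*Proof.* We first describe how to follow a segment. Let $u$ be a station of level $j$ or $j+1$ in $\mathcal N_j$, with label within $\delta_j/4$ of $v$. Let $p\in\ell$ have time in $L_j\mathbb Z$. Suppose that the segment in $\mathbb R^n$ between $u$ and $p$ has velocity within $\delta_j/4$ of $v$.

Take the points of this segment at times in $L_j\mathbb Z$, other than $u$, and round their $x$-coordinates to $\frac14\delta_jL_j\mathbb Z^d$. Each resulting step has velocity within $\delta_j/2$ of $v$. Give the rounded points the label $v^j$. Working away from $u$, choose their phases in $\varepsilon_j\mathbb Z/\mathbb Z$, and the costs of the steps, so that each step has excess in $[\varepsilon_j,2\varepsilon_j]$.

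This gives a path of links between $u$ and a good station at the time of $p$. The construction works both forwards and backwards in time. By (2), each link has $b_v\le(2+\kappa)\varepsilon_j$.

We now use downward induction on $j$. Suppose first that $t^+-t^-\le6L_{j+1}$, which always holds when $j=J$. Start at any good station at time $t^-$ and follow a segment as above. This uses at most $6K$ links.

Otherwise, choose $t_1^-\le t_1^+$ in $L_{j+1}\mathbb Z$ such that $t_1^--t^-$ and $t^+-t_1^+$ lie in $[2L_{j+1},3L_{j+1}]$. Induction gives a path in $\mathcal N_{j+1}$ between good stations $u^\pm$ at times $t_1^\pm$. It yields a path in $\mathcal N_j$ whose vector differs by $\omega_{u^+}-\omega_{u^-}$, where $\omega_{u^\pm}\in B^{j+1}_{v^{j+1}}$. By Lemma 3(a), this changes $b_v$ by at most $C\varepsilon_{j+1}$.

After the move, $u^\pm$ satisfies $|x-x_0-tv|\le2\delta_{j+1}L_{j+1}$, and its time differs from $t^\pm$ by between $L_{j+1}$ and $4L_{j+1}$. Since $2\delta_{j+1}\le\delta_j/4$, we can extend the path to the times $t^\pm$ by following two segments. This uses at most $8K$ links, so the total increase in $b_v$ is at most $C\varepsilon_j$. ∎

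### 5.2. An undirected graph with integer weights

For a vertex $u$ of $\mathcal N_0$, write $z_u=(p_u,a_u)$ with $p_u\in\mathbb R^n$ and $a_u\in[0,1)$. Give an edge $e$ from $u$ to $u'$ the weight
$$\operatorname{wt}(e)=a(Z_e)+a_u-a_{u'}.$$
This is an **integer**, because $z_{u'}=z_u+Z_e$ in $\mathbb M$. The weight of a directed path differs from its cost by less than $1$.

Define the *slack* of a path as its weight minus the norm of its displacement. Slack is superadditive. Since $\varepsilon_0=1$, directed paths have slack at least $-2$. By concavity this remains true if they begin or end at midpoints of edges. It also holds when they are traversed backwards. In particular, each edge has weight at least $L_0/C-2$.

A *turn* consists of two half-edges meeting at a vertex, one traversed forwards and the other backwards. By (T2), its displacement has norm at most $CL_0\delta_0=C\sqrt{L_0}$. Its weight is at least $L_0/C-2$. Fix $L_0$ so large that all weights are positive and all turns have slack at least $2$.

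Make this construction $n$ times, with each coordinate of $\mathbb R^n$ in turn serving as time, choosing the constants to work for all $n$ cases. As in [6], we join the results by edges with spare length. Let $H$ be the undirected disjoint union of the $n$ networks and the standard grid on $\mathbb Z^n$, with each network vertex $u$ joined to the grid point $\lfloor p_u\rfloor$. For a grid point $q$, put $p_q=q$. Grid edges and joining edges are called *auxiliary*, and an auxiliary edge $uu'$ has weight $\lceil\|p_u-p_{u'}\|\rceil+2$.

Cut out the turns and auxiliary edges from a simple path in $H$. Each has slack at least $2$, and each remaining piece has slack at least $-2$. As in $(*)$,
$$d_H(u,u')\ge\|p_u-p_{u'}\|-2\qquad\text{for all vertices }u,u'. \tag{8}$$

Now let $p,q\in\mathbb Z^n$ with $0<|p-q|\le L_J$. Take as time a coordinate in which they differ most. The line through them then has $|v|\le1$. Round their times down to $L_0\mathbb Z$ and apply Lemma 6 with $j=0$. The resulting path has its ends within $C$ of $p$ and $q$. Its excess is at most $C$, since $\Phi\le b_v$ and $\sum\varepsilon_i\le2$. Completing it with auxiliary edges gives
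$$d_H(p,q)\le\|p-q\|+C\qquad(p,q\in\mathbb Z^n,\ |p-q|\le L_J). \tag{9}$$

Finally, the load of $\mathcal N_0$ is at most $\Lambda$, and its scale is fixed. So only boundedly many edges start over any unit cube of $\mathbb R^n$. Edges have bounded displacement, and no vertex is isolated. Thus $H$ has bounded degrees, bounded weights, and boundedly many vertices over each unit cube.

### 5.3. Passing to $\mathbb Z^n$

The remaining steps are variants of reductions in [6] and [11]. Multiply all weights by a large integer $\lambda$, and subdivide all edges into unit edges.

To reduce degrees, fix $m$ such that $2^m$ exceeds all degrees of $H$. At a vertex of degree $g\ge4$, replace the $g$ outgoing segments of length $m$ by $g$ complete binary trees of depth $m$, rooted at the outer ends of the segments. For each pair of these trees, identify a leaf of one with a leaf of the other, using each leaf at most once. Within this gadget any two roots are at distance $2m$, as before. All degrees are now at most $3$.

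Assign each gadget vertex to the vertex of $H$ it replaces, and each other vertex to a nearest vertex of $H$. This assigns at most $C\lambda$ vertices to each cube $q+[0,1)^n$, including one of degree $2$.

Since $n\ge2$, we can fix $\lambda$ with $C\lambda\le\lambda^n$. Identify the vertices assigned to this cube with distinct points of the block $\lambda q+\{0,\dots,\lambda-1\}^n$. Arrange the unused points of the block in a path, and attach one end of it to the vertex of degree $2$.

We obtain an unweighted graph $G_J$ on $\mathbb Z^n$ of maximum degree $3$. Points in the blocks of $q$ and $q'$ are at distance $\lambda d_H(q,q')+O(1)$. By (8) and (9),
$$d_{G_J}(p,q)\ge\|p-q\|-C\quad\text{for all }p,q,\qquad d_{G_J}(p,q)\le\|p-q\|+C\quad\text{if }|p-q|\le L_J .$$

By the first inequality, adjacent vertices of $G_J$ are a uniformly bounded distance apart. So a subsequence of $(G_J)$ stabilizes on every finite set, and defines a graph $G$ of maximum degree at most $3$. The lower bound passes to $G$, since each path of $G$ lies in some $G_J$. The upper bound passes to $G$, since for fixed $p,q$ and all large $J$ the shortest paths lie in one finite set. This proves Theorem 1. ∎

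## 6. Proof of Theorem 2

We store more information in the distances of a manifold than a uniform graph can hold. The counting is in the spirit of the lower bounds of Abboud and Bodwin for additive spanners [1]. In this section $C$ denotes absolute constants.

For each $i\ge1$ we will choose a small number $r=r_i\le1/(40i)$. Put
$$L=r^{-3},\qquad\eta=r^2/4 .$$
Then $\eta L\ge10i$ and $(1-\eta)\cosh r\ge1$.

Let $X_i$ be a closed connected hyperbolic $9$-manifold with injectivity radius greater than $100L$, and let $V$ be its volume. Such manifolds exist because closed hyperbolic manifolds exist in every dimension [5] and their fundamental groups are residually finite. Mark two points of $X_i$ at distance $10$.

**Many separated segments.** Choose a geodesic segment of length $L$ in $X_i$ at random, according to Liouville measure. Each of its points is uniformly distributed. It passes within $5L$ of a marked point with probability at most $1/2$.

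The $4r$-neighbourhood of a fixed segment of length $L$ has volume at most $CLr^8$. Sampling the random segment at spacing $r$ shows that it passes within $3r$ of the fixed one with probability at most $CL^2r^7/V=Cr/V$.

So we can greedily choose a family $\Sigma_i$ of at least $V/(Cr)$ segments of length $L$, at distance more than $3r$ from each other and more than $5L$ from the marked points.

**The manifold.** Form the infinite connected sum $(M,g_0)$ of $X_1,X_2,\dots$ by removing unit balls about marked points and inserting copies of one fixed smooth neck.

For each $\xi\in\Sigma_i$, choose a smooth function $\varphi_\xi\colon M\to[0,1]$ that equals $1$ on $\xi$, is supported within distance $r$ of $\xi$, and satisfies $|\nabla\varphi_\xi|\le C/r$ and $|\nabla^2\varphi_\xi|\le C/r^2$. Given subsets $A_i\subset\Sigma_i$, put
$$g=\Bigl(1-\eta\sum_{\xi\in A_i}\varphi_\xi\Bigr)^2g_0$$
on the $i$th piece, and $g=g_0$ on the necks.

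The conformal factor is bounded in $C^2$, and $g_0/4\le g\le g_0$. So $g$ is complete, has bounded sectional curvature, and has unit balls of volume bounded below. By the theorem of Cheeger, Gromov and Taylor [8], these properties imply a positive lower bound on the injectivity radius.

Let $p_\xi,q_\xi$ be the ends of $\xi\in\Sigma_i$. We claim that
$$d_g(p_\xi,q_\xi)\le L-\eta L\ \text{ if }\xi\in A_i,\qquad d_g(p_\xi,q_\xi)=L\ \text{ if }\xi\notin A_i. \tag{10}$$

The first statement is clear. For the second, note that a curve from $p_\xi$ of $g$-length at most $L$ stays in the hyperbolic ball of radius $2L$ about $p_\xi$. In this ball, the nearest-point projection to $\xi$ is $1$-Lipschitz for $g_0$. At distance more than $r$ from $\xi$, it is locally $(1/\cosh r)$-Lipschitz. Now $g=g_0$ within $2r$ of $\xi$, and $g\ge(1-\eta)^2g_0$ throughout the ball. So the projection does not increase $g$-length, which proves (10).

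**Choosing the sets $A_i$.** Fix a maximal $1$-separated set $Y_i\subset X_i$. It has at most $CV$ points. An *$i$-model* is a weighted graph on $Y_i\times\{1,\dots,i\}$, with weights in $L^{-1}\mathbb Z\cap[0,i]$, whose edges join only vertices lying over points at distance at most $i$. There are at most $(iL+2)^{C_iV}$ such models, where $C_i$ depends only on $i$.

A model *encodes* the set of those $\xi\in\Sigma_i$ for which it contains a path of weight at most $L-\eta L/2$ from a vertex within distance $i$ of $p_\xi$ to a vertex within distance $i$ of $q_\xi$.

Choose $r=r_i$ so small that
$$2^{1/(Cr)}>(ir^{-3}+2)^{C_i}.$$
This condition does not involve $V$. It implies that $\Sigma_i$ has more subsets than there are $i$-models. Let $A_i$ be a subset encoded by no $i$-model.

**No uniform graph approximates $(M,g)$.** Suppose that $G$ does. Then there are a constant $E$ and a map $\pi$ from the vertices of $G$ to $M$ that changes distances by at most $E$ and has $E$-dense image. Below, $O(1)$ may depend on $G$ and $E$, but not on $i$.

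Take the subgraph induced by the vertices mapped within $g_0$-distance $3L$ of some $p_\xi$ with $\xi\in\Sigma_i$. Assign each such vertex to a point of $Y_i$ nearest to its image, and round all edge lengths down to multiples of $1/L$. Since $G$ is uniform, each point receives $O(1)$ vertices, edges join points at distance $O(1)$, and weights are $O(1)$. For large $i$, after adding isolated vertices, this is an $i$-model.

If $\xi\in A_i$, take a shortest path of $G$ between vertices mapped within $E$ of $p_\xi$ and $q_\xi$. By (10), its length is at most $L-\eta L+O(1)$. For large $i$ it lies in our subgraph and shows that $\xi$ belongs to the encoded set.

Conversely, suppose that $\xi$ belongs to the encoded set. The witnessing path has $O(L)$ edges, because the edge lengths of $G$ are bounded below. So rounding changed its length by $O(1)$, and for large $i$
$$d_g(p_\xi,q_\xi)\le L-\eta L/2+2i+O(1)<L .$$
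By (10), $\xi\in A_i$.

Thus the model encodes $A_i$, a contradiction. ∎
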